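# Polynomial mixing for a stochastic Schrödinger equation without damping in the whole space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing Schrödinger equation in $\mathbb R^d$, $d\ge7$, with a saturated cubic nonlinearity and a localized, non-degenerate white-in-time force of arbitrary size. We prove that it has a unique invariant measure among outgoing states and mixes at a polynomial rate, even when there is no damping. The rate is uniform as the damping vanishes, and the invariant measures converge in this limit. The main step is a bound on the potential energy that is uniform in time. It rests on a nonlinear Strichartz estimate, which we derive from Serre's compensated integrability.

## 1. Introduction

This paper concerns the long-time statistics of
$$
du=\big(i\Delta u-i\,g(|u|^2)u-\lambda u\big)\,dt+Q\,dW,\qquad x\in\mathbb R^d. \tag{1.1}
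$$
Here $\lambda\ge0$ is the damping, and the Wiener process $QW$ is regular and decays in space. The nonlinearity is defocusing and translation invariant. The model case is $g(\rho)=\rho/(1+\rho/\rho_*)$, with any saturation level $\rho_*>0$.

Our main interest is $\lambda=0$. The drift is then Hamiltonian and the expected mass grows linearly. A steady state can form only if dispersion carries away what the noise injects. We show that this happens in high dimensions. The precise statements are Theorems 2.5 and 2.7.

**Theorem 1.1.** *Let $d\ge7$, let $\lambda_0>0$, and let $g$ and $Q$ satisfy Assumptions 2.1–2.3, which contain no smallness condition.*

1. *For every $\lambda\in[0,\lambda_0]$, including $\lambda=0$, equation (1.1) has a unique invariant probability measure $\mu_\lambda$ on a Banach space $X$ of outgoing states. Moreover, $\mu_\lambda\to\mu_0$ as $\lambda\to0$.*
2. *For some $\gamma>0$, all regular localized data $u_0$ and all bounded Lipschitz observables $\psi$,*
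$$
\Big|\mathbb E\psi(u(t;u_0))-\int\psi\,d\mu_\lambda\Big|\le C(1+t)^{-\gamma},
$$
*with $C$ independent of $t$ and $\lambda$.*

For $\lambda>0$ and power nonlinearities, invariant measures were constructed in [13, 9]. Uniqueness in $\mathbb R^d$, $d\le3$, was proved for large $\lambda$ in [2], and Nguyen and Seong [19] obtained polynomial mixing in that regime. Nersesyan and Pan [18] then treated the cubic equation on the line for every $\lambda>0$, with a sufficiently non-degenerate noise. For bounded domains, see [6, 3, 16]. In all these works, damping provides both the moment bounds and the contraction.

Radiation is known to act as dissipation for finite systems coupled to linear fields [12, 8]. For unforced Schrödinger equations in high dimensions, it produces the attractors of Tao [21, 22]. To our knowledge, Theorem 1.1 is the first mixing result for an undamped stochastic Schrödinger equation in $\mathbb R^d$ with a translation-invariant nonlinearity. It does not contain the theorems of [18, 19]; see Remark 2.8.

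The main difficulty is the a priori estimate. During a time $T$, the noise injects mass and energy of order $T$. The interaction Morawetz inequality is quadratic in these quantities, so it allows a potential energy of order $T$. We need order one, and we obtain it in three steps.

First, we apply Serre's determinant inequality [20] to the mass-momentum tensor. As noted in [20], this tensor is not positive for Schrödinger equations. We average it at the length $T^{1/3}$ and treat its indefinite part as a force. The result is a Strichartz estimate for large solutions that is linear in their size (Proposition A.3). A similar loss of $T^{1/3}$ appears in the planar Morawetz estimate of [4].

Second, we use this estimate in a double Duhamel argument, a device from [5, 21]. It shows that the waves emitted before and after a well-chosen time are almost orthogonal.

Third, we induct from long time scales down to short ones, in the spirit of large-scale regularity theory [1]. This gives a pathwise bound that is polynomial in the noise (Proposition 3.1).

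Mixing then follows from a Girsanov coupling in the tradition of [7, 14, 6]. The control acts on a bounded region of phase space, and dispersion removes the rest of the difference.

Section 2 states the assumptions and results. Section 3 proves the a priori bounds, and Section 4 proves the main theorems. Appendix A contains the Strichartz estimate, and Appendix B collects auxiliary lemmas.

## 2. Assumptions and main results

### 2.1. The functional settings

Throughout, $d\ge7$ and $0\le\lambda\le\lambda_0$. **No constant depends on $\lambda$.** We write $\|\cdot\|_p$ for the $L^p$ norm, $\langle u,v\rangle=\operatorname{Re}\int u\bar v$, $\langle x\rangle=(1+|x|^2)^{1/2}$, and $S(t)=e^{-\lambda t}e^{it\Delta}$. The space $\Sigma^m$ has norm $\|(1+|x|^2-\Delta)^{m/2}u\|_2$, and $\|\cdot\|_*$ denotes the norm of $\Sigma^{3d}$.

**Assumption 2.1.** The function $g:[0,\infty)\to[0,\infty)$ is nondecreasing. The map $F(u)=g(|u|^2)u$ is $C^2$ on $\mathbb C=\mathbb R^2$, with $|F'(u)|\le C\min(1,|u|^2)$ and $|F''(u)|\le C$.

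Let $W$ be a cylindrical Wiener process on a separable real Hilbert space $U$.

**Assumption 2.2.** The operator $Q:U\to\Sigma^{3d}$ is Hilbert–Schmidt.

**Assumption 2.3.** The range of $Q$ contains $\Sigma^m$ for some integer $m$.

By the closed graph theorem, $Q$ then has a bounded right inverse $Q^{-1}:\Sigma^m\to U$. Any nonzero multiple of $(1+|x|^2-\Delta)^{-m/2}$ on $U=L^2$, with $m>4d$, satisfies both assumptions.

Set
$$
r=\frac{2(d+1)}{d-1},\qquad q=\frac{2(d+1)}d,\qquad Y=L^r+L^4,\qquad Y'=L^{r'}\cap L^{4/3},
$$
and
$$
[\phi]_\beta=\sup_{t\ge0}\,(1+t)^\beta\|e^{it\Delta}\phi\|_Y .
$$
Fix $\alpha\in(\frac12,\frac d4-1)$. The phase space $X$ is the closure of the Schwartz class for the norm $\|\cdot\|_X=[\cdot]_\alpha$. It is separable and contains $\Sigma^{3d}$, and $S(t)$ is a strongly continuous contraction semigroup on it.

Let $k(t)=\min(t^{-d/(d+1)},t^{-d/4})$. The dispersive estimate $\|S(t)\phi\|_p\le Ct^{-d(1/2-1/p)}\|\phi\|_{p'}$, $p\ge2$, gives
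$$
[S(s)\phi]_\beta\le C(1+s)^\beta k(s)\|\phi\|_{Y'},\qquad 0\le\beta\le d/4. \tag{2.1}
$$
In particular, $S(s)$ maps $Y'$ into $X$, with a norm that is integrable over $s\in(0,\infty)$.

**Proposition 2.4.** *For $\zeta\in C([0,T];X)$, the equation*
$$
u(t)=\zeta(t)-i\int_0^tS(t-s)F(u(s))\,ds \tag{2.2}
$$
*has a unique solution in $C([0,T];X)$. It depends continuously on $(\zeta,\lambda)$.*

The proof is in Appendix B. The choice $\zeta(t)=S(t)u_0+\int_0^tS(t-s)Q\,dW$ defines the solution $u(t;u_0)$ of (1.1) and a Feller semigroup $P_t$ on $X$.

### 2.2. Unique ergodicity

We measure the potential energy and its localization by
$$
K(u)=\int\min(|u|^2,|u|^4)\,dx,\qquad \Phi(u)=\int\langle x\rangle^2\min(|u|^2,|u|^4)\,dx .
$$

**Theorem 2.5.** *Under Assumptions 2.1–2.3, for every $\lambda\in[0,\lambda_0]$, the semigroup $P_t$ has exactly one invariant probability measure $\mu_\lambda$ on $X$. For every $n$, we have $\sup_\lambda\int\Phi^n\,d\mu_\lambda<\infty$. Moreover, $\mu_\lambda\to\mu_0$ weakly as $\lambda\to0$.*

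**Remark 2.6.** Membership in $X$ is a radiation condition, and some such condition is necessary. For $g=0$ and $\lambda=0$, one can add to a stationary solution a time-periodic free wave in $L^4$ with a uniform random phase.

### 2.3. Polynomial mixing

Call $\psi:X\to\mathbb R$ an *observable* if $|\psi|\le1$ and $\psi$ is $1$-Lipschitz.

**Theorem 2.7.** *Let Assumptions 2.1–2.3 hold and let $0<\gamma<\frac d4-1-\alpha$. There are $C,n>0$ such that, for all $\lambda\in[0,\lambda_0]$, $u_0\in\Sigma^{3d}$, $t\ge0$ and all observables $\psi$,*
$$
\Big|P_t\psi(u_0)-\int\psi\,d\mu_\lambda\Big|\le C(1+\|u_0\|_*)^n(1+t)^{-\gamma}.
$$

**Remark 2.8.** Taking $\alpha$ near $\frac12$ allows any $\gamma<(d-6)/4$. We do not claim that this exponent is optimal, but free waves decay only algebraically, so an algebraic rate is expected.

Our proof does not cover $d\le6$, pure powers, or degenerate noise, although Section 3 does not use Assumption 2.3. The unsaturated cubic equation is energy-supercritical in our dimensions, and it has smooth solutions that blow up for $d=8,9$ [17].

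## 3. Moment estimates

The estimates of this section are pathwise. A *driving path* is a map $\Gamma:(-\infty,0]\to\Sigma^{3d}$ that, for some $T_0\ge0$, vanishes on $(-\infty,-T_0)$ and is continuous on $[-T_0,0]$. Let $y$ vanish for $t\le-T_0$ and solve
$$
\partial_ty=(i\Delta-\lambda)y+N,\qquad N=-iF(y)+f, \tag{3.1}
$$
where
$$
f=(i\Delta+1-\lambda)\Gamma-i\big(F(y+\Gamma)-F(y)\big).
$$
Since $F$ is Lipschitz, the Picard iterates converge in $L^2$ and stay bounded in $\Sigma^1$. Hence $N$ is bounded in $\Sigma^1\cap W^{1,1}$, and $y$ is continuous in $\Sigma^1$ and in $X$. Put $u=y+\Gamma$. On any interval where $d\Gamma=-\Gamma\,dt+Q\,dW$, the function $u$ solves (1.1).

Sobolev embedding and Assumption 2.1 give
$$
|f|\le C\|\Gamma\|_*\langle x\rangle^{-d-5},\qquad |\nabla f|\le C\|\Gamma\|_*\langle x\rangle^{-d-5}(1+|\nabla y|). \tag{3.2}
$$

**Proposition 3.1.** *There are $\delta_0\in(0,1)$ and $n_0\ge1$, depending only on $d$, with the following property. If $A\ge1$ and $\|\Gamma(-s)\|_*\le A+s^{\delta_0}$ for all $s\ge0$, then*
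$$
\Phi(y(0))+\Phi(u(0))+\|N(0)\|_{Y'}\le CA^{n_0},
$$
*with $C$ independent of $T_0$.*

For a time scale $T\ge1$, write
$$
\omega=\langle x/T\rangle,\qquad Dv=\omega|v|+|\nabla v|,\qquad \|v\|_T=\|Dv\|_2 .
$$
We have $\|S(t)v\|_T\le C(1+t/T)\|v\|_T$. For $s\le t\le0$, let
$$
y_s(t)=\int_s^tS(t-\tau)N(\tau)\,d\tau,\qquad \|\phi\|_{[s]}^2=\sup_{[s,0]}\|\phi\|_2^2+\lambda\int_s^0\|\phi\|_2^2\,dt .
$$
Define
$$
M(T)=\sup_{-T\le s\le0}\|y_s\|_{[s]}^2,\qquad E(T)=\sup_{-T\le s\le0}\|Dy_s\|_{[s]}^2,\qquad B(T)=\int_{-T}^0\|N\|_{W^{1,1}}\,dt .
$$
Fix a small $\varepsilon=\varepsilon(d)>0$ and put $c_0=1/(20d)$. The induction hypothesis is
$$
M(T)\le T^{1+2\varepsilon},\qquad E(T)\le T^{1+4\varepsilon},\qquad B(T)\le T^{19/10}. \tag{$\mathrm H_T$}
$$
The symbol $\lessapprox$ denotes an inequality up to a factor $CT^{C'\varepsilon}$, where $C'$ depends only on $d$.

**Lemma 3.2.** *Let $T\ge1$. Suppose that $(\mathrm H_{T'})$ holds for all $T'\ge8T$ and that $a:=\sup_{[-8T,0]}\|\Gamma\|_*\le T^{\varepsilon/4}$. Then*
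$$
M(T)\le C\big(T^{1-c_0}+aT^{1+3\varepsilon/2}\big),\qquad E(T)\le C\big(T^{1-c_0}+aT^{1+3\varepsilon}\big),\qquad B(T)\lessapprox T^{11/6}.
$$

*Proof.* On $I=[-6T,0]$, write $y=v+z$ with $v=y_{-8T}$. Then $\|v\|_T^2\le CT^{1+4\varepsilon}$.

*Step 1: the remote past.* Let $T_j=2^j\cdot8T$. We have $z=\sum_{j\ge0}z_j$, where
$$
z_j(t)=\int_{-2T_j}^{-T_j}S(t-s)N(s)\,ds=S(t+T_j)\,y_{-2T_j}(-T_j).
$$
Here $t-s\ge T_j/4$ for $t\in I$. The dispersive estimate, $d\ge7$ and $(\mathrm H_{2T_j})$ give
$$
\|z_j\|_{W^{1,\infty}}\le CT_j^{-8/5},\qquad \|z_j\|_{H^1}\le CT_j^{1/2+2\varepsilon},\qquad \|\omega z_j\|_2\le CT^{-1}T_j^{3/2+2\varepsilon}.
$$
Interpolating and summing over $j$, we get on $I$
$$
\|z\|_{W^{1,\infty}}\le CT^{-8/5},\qquad \|\omega^{1/2}z\|_4+\|\nabla z\|_4\le CT^{-1/2},\qquad \|z\|_{W^{1,3}}\le C. \tag{3.3}
$$
Let $e=-i(F(v+z)-F(v))$. Then
$$
|e|\le C(|v|+|z|)|z|,\qquad |\nabla e|\le C|z||\nabla v|+C(|v|+|z|)|\nabla z|,
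$$
so $\|e\|_T\le C/T$. Thus, on $I$,
$$
\partial_tv=i\Delta v-iF(v)+h,\qquad h=-\lambda v+e+f,\qquad \int_I\|e\|_T\,dt\le C. \tag{3.4}
$$
By (3.3), we may replace $\nabla y$ by $\nabla v$ in (3.2).

*Step 2: space-time bounds.* Let $\mathcal L(v)=\int_I\int\langle x\rangle^{-3}(|v|^2+|\nabla v|^2)$. In the Morawetz estimate (A.3), the force $f$ contributes at most $Ca\sqrt{T\mathcal L(v)}$. Therefore
$$
\mathcal L(v)\le C\Big(\sqrt{M(8T)E(8T)}+\sqrt{E(8T)}+a^2T\Big)\le CT^{1+3\varepsilon}. \tag{3.5}
$$
Also $\int_I\int Dv\,Df\le Ca(T+\mathcal L(v))$, so $\int_I\int Dv\,Dh\le CT^{1+4\varepsilon}$. Proposition A.3 now yields
$$
\int_I\mathfrak m\,dt\lessapprox T^{4/3+1/d},\qquad \mathfrak m(t):=\|\omega^{2/3}v(t)\|_r^q. \tag{3.6}
$$
Since $K(v)\le\min(\|v\|_2^2,\|v\|_r^r)\le\|v\|_2^{2/d}\,\mathfrak m$ and $\frac43+\frac2d<\frac53$,
$$
\int_IK(v)\,dt\le CT^{5/3}. \tag{3.7}
$$

*Step 3: the source.* For $t\in I$, let $H$ denote either $N(t)$ or $F(v(t))$. We claim that
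$$
\|H\|_T\lessapprox T^{1/2},\qquad \|H\|_{W^{1,1}}\lessapprox T^{1/2}(1+K(v))^{1/2}\lessapprox T,\qquad \|\omega\,DF(v)\|_1\lessapprox T, \tag{3.8}
$$
$$
\|\nabla H\|_{5/4}\lessapprox T^{4/5},\qquad \|\omega H\|_{5/4}\lessapprox1+\mathfrak m^{\frac{4d}{5(d-1)}}. \tag{3.9}
$$
The term $f$ obeys these bounds by (3.2). The first bound in (3.8) holds because $F$ is Lipschitz. The second follows from (3.3) and
$$
|F(y)|+|\nabla F(y)|\le C\big(\min(1,|v|^2)+|z|^2\big)\big(|v|+|\nabla v|+|z|+|\nabla z|\big).
$$
The third follows from $\omega|F(v)|+|\nabla F(v)|\le C|v|\,Dv$.

Interpolation in (3.8) gives the first bound in (3.9). For the last one, use $|F(y)|+|F(v)|\le C|v|^{4r/5}+C|z|^3$, together with $\omega^{5/4}\le\omega^{2r/3}$ and
$$
\|\omega|z|^3\|_{5/4}\le\|\omega^{1/2}z\|_4^2\,\|z\|_{10/3}\le C.
$$
Now (3.7), (3.8) and the Cauchy–Schwarz inequality give $B(T)\lessapprox T^{11/6}$.

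*Step 4: almost orthogonality.* By (3.6) and the weak-type maximal inequality, each subinterval of $[-5T,-T]$ of length $T$ contains a time $t_0$ such that
$$
\int_{I\cap[t_0-\tau,\,t_0+\tau]}\mathfrak m\,dt\lessapprox\tau\,T^{1/3+1/d}\qquad\text{for all }\tau>0. \tag{3.10}
$$
Fix such a $t_0$. Let $J(t)=x+2i(t-t_0)\nabla$, and let $\mathcal A(t)$ be either the identity or $J(t)/T$. Then
$$
\mathcal A(t)S(t-s)=S(t-s)\mathcal A(s),\qquad |\mathcal A(t)\phi|\le\omega|\phi|+2T^{-1}|t-t_0|\,|\nabla\phi|.
$$
We claim that
$$
\int_{t_0}^0\int_{-8T}^{t_0}\big|\big\langle\mathcal A(t)S(t-s)N(s),\,i\mathcal A(t)F(v(t))\big\rangle\big|\,ds\,dt\le CT^{1-c_0}. \tag{3.11}
$$
Put $\tau_0=T^{-1/(20d)}$ and $\tau_1=T^{0.68}$. Whenever $t-s\le\tau$, both $s$ and $t$ lie within $\tau$ of $t_0$.

The region $t-s\le\tau_0$ contributes $\lessapprox\tau_0^2T=T^{1-1/(10d)}$, by the first bound in (3.8).

Next consider $\tau/2<t-s\le\tau$ with $\tau_0\le\tau\le\tau_1$. Since $d\ge7$,
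$$
\frac{4d}{5(d-1)}<1,\qquad \Big(\frac13+\frac1d\Big)\frac{4d}{5(d-1)}\le\frac49 .
$$
By the $L^{5/4}\to L^5$ dispersive estimate, (3.9), (3.10) and Hölder's inequality, this region contributes
$$
\lessapprox\tau^{2-3d/10}\big(T^{4/9}+\tau T^{-1/5}\big)^2\le4\,\tau^{2-3d/10}\,T^{0.96}.
$$
The power of $\tau$ is negative, so the dyadic sum is $\lessapprox T^{0.975}$.

Finally, let $\tau/2<t-s\le\tau$ with $\tau\ge\tau_1$. Here we use
$$
|\mathcal A(t)S(t-s)N(s)|\le C\omega\,\tau^{-d/2}\|N(s)\|_{W^{1,1}}.
$$
The integral of $\|N(s)\|_{W^{1,1}}$ over the relevant $s$ is $\lessapprox\tau T$. This follows from (3.8) if $\tau\le T$, and from $(\mathrm H_{8T})$ otherwise. By the last bound in (3.8), the contribution is $\lessapprox\tau^{-3/2}T^2$. The dyadic sum is $\lessapprox T^{0.98}$. This proves (3.11) for small $\varepsilon$.

*Step 5: conservation laws.* On $[t_0,0]$, write $w=y_{t_0}=v-\zeta$, where
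$$
\zeta(t)=S(t-t_0)v(t_0)=\int_{-8T}^{t_0}S(t-s)N(s)\,ds .
$$
Estimate (A.3) with $g=0$ applies to $\zeta$. Together with (3.5), it gives $\mathcal L(w)\le CT^{1+3\varepsilon}$ on this interval. Since $w(t_0)=0$,
$$
\tfrac12\|\mathcal Aw(t)\|_2^2+\lambda\int_{t_0}^t\|\mathcal Aw\|_2^2
=\int_{t_0}^t\Big[\langle\mathcal Av,-i\mathcal AF(v)\rangle+\langle\mathcal A\zeta,i\mathcal AF(v)\rangle+\langle\mathcal Aw,\mathcal Ae\rangle+\langle\mathcal Aw,\mathcal Af\rangle\Big].
$$
We bound the four integrals from above.

- The first vanishes for $\mathcal A=1$. For $\mathcal A=J/T$, use (A.4), (3.4), (3.5), (3.7) and $\langle F(v),v\rangle\ge0$. They give the bound $C(T^{2/3}+aT^{1+3\varepsilon/2})$.
- The second is at most $CT^{1-c_0}$ by (3.11).
- The third is $\lessapprox T^{1/2}$ by (3.4).
- By (3.2), the fourth is at most $Ca\sqrt{T\mathcal L(w)}\le CaT^{1+3\varepsilon/2}$ for $\mathcal A=1$. It is at most $Ca(T+\mathcal L(w)+\mathcal L(v))\le CaT^{1+3\varepsilon}$ for $\mathcal A=J/T$.

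For $s\in[-T,0]$ we have $y_s(t)=w(t)-S(t-s)w(s)$, and hence $\|\mathcal Ay_s\|_{[s]}\le C\|\mathcal Aw\|_{[t_0]}$. The choice $\mathcal A=1$ gives the bound on $M(T)$.

To bound $E(T)$, use one time $t_0$ in $[-5T,-4T]$ and another in $[-2T,-T]$. On $[-T,0]$, both $\nabla$ and $x/T$ are linear combinations, with bounded coefficients, of the two corresponding operators $J/T$. ∎

*Proof of Proposition 3.1.* Take $\delta_0=\varepsilon/5$ and $T_*=C_*A^{4/\varepsilon}$, with $C_*$ large. For $T\ge T_*$ we have $a\le T^{\varepsilon/4}$, and the conclusions of Lemma 3.2 imply $(\mathrm H_T)$.

For a fixed driving path, $M$, $E$ and $B$ are bounded functions of $T$. So $(\mathrm H_T)$ holds for all sufficiently large $T$. By downward induction, it holds for all $T\ge T_*$. At the scale $T_*$, (3.3) gives
$$
\Phi(y(0))\le C\|\langle x\rangle v(0)\|_2^2+C\|\langle x\rangle^{1/2}z(0)\|_4^4\le CT_*^4 .
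$$
The other two bounds follow from $\|\Gamma(0)\|_*\le A$, (3.2) and Lemma B.1. ∎

Fix $\delta\in(0,\delta_0)$ so small that $\alpha+n_0\delta<\frac d4-1$. It will be decreased later. For $A\ge1$, let $\mathcal K(A)$ be the set of states $u(0)$ produced by driving paths with
$$
\|\Gamma(-s)\|_*\le\max(A,s^\delta),\qquad s\ge0 .
$$
This set is analytic, hence universally measurable. It contains the ball of radius $A$ in $\Sigma^{3d}$. The solution of (1.1) starting from a point of $\mathcal K(A)$ is obtained by continuing its driving path as
$$
\Gamma(t)=e^{-t}\Gamma(0)+Z(t),\qquad Z(t)=\int_0^te^{-(t-s)}Q\,dW(s). \tag{3.12}
$$
We will use the following random variables, which are controlled by Lemma B.3:
$$
\xi=\sup_{t\ge0}\,(1+t)^{-\delta/2}\|Z(t)\|_*,\qquad \xi_t=\sup_{0\le s\le t}(1+s)^{-\delta/2}\|Z(t-s)\|_* .
$$

**Lemma 3.3.**

1. *If $\phi\in\mathcal K(A)$ and $0\le\beta<\frac d4-1-n_0\delta$, then $\Phi(\phi)+[\phi]_\beta\le CA^{n_0}$.*
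2. *If $u_0\in\Sigma^{3d}$, then $u(t;u_0)\in\mathcal K\big(4(1+\|u_0\|_*+\xi_t)^2\big)$. In particular, $\sup_{t,\lambda}\mathbb E\,\Phi(u(t;u_0))^n<\infty$ for every $n$.*

*Proof.* Applying Proposition 3.1 to time shifts of the driving path gives the bound on $\Phi$ and
$$
\|N(-s)\|_{Y'}\le C(A+s^\delta)^{n_0}. \tag{3.13}
$$
Part 1 follows from (2.1) and $\phi=\Gamma(0)+\int_0^\infty S(s)N(-s)\,ds$. Part 2 follows from (3.12) and the inequality $b(1+s)^{\delta/2}\le\max(4b^2,s^\delta)$ for $b\ge1$. ∎

The last lemma of this section shows that a long quiet period brings the state close to zero.

**Lemma 3.4.** *For every $a_0>0$ there is $T_1\ge1$ with the following property. If $\|\Gamma(-s)\|_*\le1/T_1$ for $s\le T_1$ and $\|\Gamma(-s)\|_*\le s^\delta$ for $s>T_1$, then $\|u(0)\|_X\le a_0$.*

*Proof.* Write $T_1=64T$. All terms $o(1)$ refer to $T\to\infty$ and are uniform in $\Gamma$ and $\lambda$.

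For $t\in[-T,0]$ we have $\|\Gamma(t-s)\|_*\le1+(2s)^\delta\le C+s^{\delta_0}$. Hence $\Phi(y(t))\le C$ on $[-T,0]$. By the proof of Proposition 3.1, $(\mathrm H_{T'})$ also holds for all $T'\ge C$.

Lemma 3.2 at the scale $8T$ gives $M(8T)+E(8T)\le CT^{1-c_0}$. The first inequality in (3.5), at the scale $T$, then gives $\mathcal L(v)\le CT^{1-c_0}$. Now use (3.3) and
$$
K(y)\le\int_{|x|\le R}|y|^2+R^{-2}\Phi(y).
$$
They show that the mean of $K(y)$ over $[-T,0]$ is $o(1)$. By Lemma B.1, so is the mean of $\|N\|_{Y'}$.

For $t\in[-T/2,0]$, estimates (2.1) and (3.13) give
$$
\|y(t)\|_X\le C\int_{-T}^t(1+t-s)^\alpha k(t-s)\|N(s)\|_{Y'}\,ds+o(1).
$$
The kernel is integrable, so averaging in $t$ yields $t_*\in[-T/2,0]$ with $\|y(t_*)\|_X=o(1)$. As long as $\|y\|_X\le1$ after $t_*$, Duhamel's formula and Lemma B.1 give
$$
\|y(t)\|_X\le o(1)+C\sup_{[t_*,t]}\|y\|_X^{r-1}.
$$
Since $r>2$, a continuity argument gives $\|y(0)\|_X=o(1)$. Finally, $\|\Gamma(0)\|_X\le C/T$. ∎

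## 4. Unique ergodicity and polynomial mixing

Both theorems use the following coupling, which is constructed in Section 4.3.

**Lemma 4.1.** *There is $n_1=n_1(d,m)$ such that the following holds for all sufficiently small $\delta$. Let $\beta\in[\alpha,\frac d4-1)$, $\phi\in\mathcal K(A)$ and $\phi'\in X$. Put $\varrho=CA^{n_1}[\phi-\phi']_\beta$. Then the solutions $u,u'$ starting from $\phi,\phi'$ can be coupled so that*
$$
\|u(t)-u'(t)\|_X\le\varrho\,(1+t)^{-(\beta-\alpha-n_0\delta)_+}\qquad\text{for all }t\ge0,
$$
*outside an event of probability at most $\mathbb P(\xi>A)+\varrho$.*

Taking $\beta=\alpha$, we obtain for every observable $\psi$
$$
\sup_{t\ge0}|P_t\psi(\phi)-P_t\psi(\phi')|\le2\,\mathbb P(\xi>A)+CA^{n_1}\|\phi-\phi'\|_X,\qquad \phi\in\mathcal K(A),\ \phi'\in X. \tag{4.1}
$$

### 4.1. Proof of uniqueness in Theorem 2.5

As in [11], we combine equicontinuity at one point with the accessibility of that point.

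Let $\phi\in X$ and $a>0$. Choose a Schwartz function $\phi_1$ with $\|\phi-\phi_1\|_X<a$. The path $\bar u(t)=S(t)(\phi-t\phi_1)$ satisfies $\|\bar u(1)\|_X<a$. It solves (2.2) with
$$
\zeta(t)=S(t)\phi+\int_0^tS(t-s)\big[iF(\bar u(s))-S(s)\phi_1\big]\,ds .
$$
The bracket belongs to $C([0,1];Y')$, in which $C([0,1];\Sigma^m)$ is dense. By Assumption 2.3 and (2.1), the integral lies in the closure in $C([0,1];X)$ of the Cameron–Martin space of the stochastic convolution. It therefore lies in the support of its law. Proposition 2.4 gives $\mathbb P(\|u(1;\phi)\|_X<a)>0$. Thus $0$ belongs to the support of every invariant measure.

Let $\nu$ be an ergodic invariant measure and $\psi$ an observable. The Cesàro means of $P_t\psi(\phi')$ converge to $\int\psi\,d\nu$ for $\nu$-almost every $\phi'$, hence for points $\phi'$ arbitrarily close to $0$. Apply (4.1) with $\phi=0$, let $\phi'\to0$, and then let $A\to\infty$. We find that the Cesàro means of $P_t\psi(0)$ converge to $\int\psi\,d\nu$. So there is at most one ergodic measure. By the ergodic decomposition, there is at most one invariant measure. ∎

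### 4.2. Proof of Theorem 2.7 and completion of Theorem 2.5

Choose $\gamma_1$ and $\beta$ with $\gamma<\gamma_1<\beta-\alpha$ and $\beta<\frac d4-1$. Take $\delta$ so small that Lemma 4.1 applies and
$$
\beta+n_0\delta<\tfrac d4-1,\qquad \beta-\alpha-(n_0+n_1)\delta\ge\gamma_1 .
$$
For large $L$, put $A_L=L^\delta/4$ and $\mathcal K_L=\mathcal K(A_L)$. Fix an observable $\psi$, and let $\mathcal O(t)$ be the oscillation of $P_t\psi$ on $\mathcal K_L$.

*Step 1: return to $\mathcal K_L$.* Let $\phi\in\mathcal K_L$ and suppose that $\sup_{[0,L]}\|Z\|_*\le L^\delta/8$. By (3.12), $\|\Gamma(L-s)\|_*$ is at most $A_L$ for $s\le L/2$, and at most $s^\delta$ for $s\ge L/2$. Thus $u(L)\in\mathcal K_L$. Since $\xi$ has all moments,
$$
\mathbb P\big(u(L;\phi)\notin\mathcal K_L\big)\le CL^{-\gamma_1},\qquad \mathcal O(t+L)\le\mathcal O(t)+CL^{-\gamma_1}. \tag{4.2}
$$

*Step 2: contraction near zero.* Let $\mathcal U=\{\phi\in\mathcal K(1):\|\phi\|_X\le a_0\}$. By Lemma 3.3, $[\cdot]_{\beta'}$ is bounded on $\mathcal K(1)$ for some $\beta'>\beta$. By interpolation, $\sup_{\mathcal U}[\cdot]_\beta\to0$ as $a_0\to0$. Choose $A\ge1$ with $\mathbb P(\xi>A)\le\frac14$. Then choose $a_0$ so that $\varrho\le\frac14$ in Lemma 4.1 for all $\phi,\phi'\in\mathcal U$.

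With probability at least $\frac12$, the coupled solutions satisfy
$$
\|u(L)-u'(L)\|_X\le L^{-(\beta-\alpha-n_0\delta)}.
$$
If in addition $u(L)\in\mathcal K_L$, then (4.1) with $A=A_L$ gives $|P_t\psi(u(L))-P_t\psi(u'(L))|\le CL^{-\gamma_1}$. Together with (4.2), this yields
$$
|P_{t+L}\psi(\phi)-P_{t+L}\psi(\phi')|\le\tfrac12\mathcal O(t)+CL^{-\gamma_1},\qquad \phi,\phi'\in\mathcal U. \tag{4.3}
$$

*Step 3: entering $\mathcal U$.* Let $T_1$ be given by Lemma 3.4 and let $\phi\in\mathcal K_L$. On the event $\{\xi_L\le\eta\}$,
$$
\|\Gamma(L-s)\|_*\le e^{-(L-s)}A_L+\eta(1+s)^{\delta/2},\qquad 0\le s\le L .
$$
The first term is at most $s^\delta/4$ for $1\le s\le L$, and it tends to zero uniformly for $s\le T_1$ as $L\to\infty$. For $s>L$ we have $\|\Gamma(L-s)\|_*\le s^\delta$.

Thus, for a fixed small $\eta$ and all large $L$, Lemma 3.4 gives $u(L;\phi)\in\mathcal U$ on this event. The event does not depend on $\phi$. By Lemma B.3, its probability is at least some $p_0>0$ independent of $L$.

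*Step 4: iteration.* Drive two solutions starting in $\mathcal K_L$ by the same noise on $[0,L]$. Step 3, (4.2) and (4.3) give
$$
\mathcal O(t+2L)\le(1-p_0/2)\,\mathcal O(t)+CL^{-\gamma_1}.
$$
Hence $\mathcal O(2jL)\le2(1-p_0/2)^j+CL^{-\gamma_1}$. Given a large $t$, take $j=\lceil2\gamma p_0^{-1}\log t\rceil$ and $L=t/(2j)$. Then the oscillation of $P_t\psi$ on $\mathcal K(t^{\delta/2})\subset\mathcal K_L$ is at most $Ct^{-\gamma}$. The Markov property, Lemma 3.3(2) and Lemma B.3 now give
$$
\sup_{s\ge0}|P_{t+s}\psi(u_0)-P_t\psi(0)|\le C(1+\|u_0\|_*)^n(1+t)^{-\gamma}. \tag{4.4}
$$

In particular, the laws of $u(t;0)$ are Cauchy for the dual-Lipschitz metric, which is complete. Their limit $\mu_\lambda$ is invariant by the Feller property, and (4.4) implies Theorem 2.7. The moment bounds for $\mu_\lambda$ follow from Lemma 3.3(2), since $\Phi$ is lower semicontinuous.

Finally, $P_t\psi(0)$ is continuous in $\lambda$ by Proposition 2.4, and it converges to $\int\psi\,d\mu_\lambda$ uniformly in $\lambda$. Hence $\mu_\lambda\to\mu_0$. ∎

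### 4.3. Proof of Lemma 4.1

We may assume $\varrho\le1$, where the constant in the definition of $\varrho$ is as large as we need. Put $a=[\phi-\phi']_\beta$ and $\sigma=n_0\delta$, and define
$$
\tau=\inf\{t\ge0:\|Z(t)\|_*>A(1+t)^{\delta/2}\}.
$$
Then $\mathbb P(\tau<\infty)=\mathbb P(\xi>A)$. By (3.12) and Proposition 3.1,
$$
1+\Phi(u(t))\le b(1+t)^\sigma\quad\text{for }t<\tau,\qquad b=CA^{n_0}.
$$
Let $\theta$, $\Pi_R$, $c$ and $\tilde k$ be as in Lemmas B.1 and B.2. Set $R(s)=(C_1b(1+s)^\sigma)^{1/c}$, with $C_1$ large. Define the adapted process $w$ by
$$
w(t)=S(t)(\phi'-\phi)-i\int_0^tS(t-s)\big(1-\mathbf 1_{s<\tau}\Pi_{R(s)}\big)H(s)\,ds,\qquad H=F(u+w)-F(u).
$$
The proof of Proposition 2.4 applies to this equation, because $\Pi_R$ is a contraction on every $L^p$.

For $t<\tau$, put
$$
m_1=\sup_{s\le t}\,(1+s)^\beta\|\theta w(s)\|_Y,\qquad m_2=\sup_{s\le t}\,(1+s)^{\beta-\sigma}\|w(s)\|_Y .
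$$
For small $\delta$ we have $(r-1)(\beta-\sigma)\ge\beta$. As long as $m_2\le1$, Lemma B.1 gives $H=H_1+H_2$ with
$$
\|\theta^{-1}H_1(s)\|_{Y'}\le Cb\,m_1(1+s)^{\sigma-\beta},\qquad \|H_2(s)\|_{Y'}\le Cm_2^{r-1}(1+s)^{-\beta}.
$$
We also have
$$
\int_0^t\tilde k(t-s)(1+s)^{-\kappa}\,ds\le C(1+t)^{-\kappa},\qquad 0\le\kappa\le\tfrac d4-1. \tag{4.5}
$$
Apply Lemma B.2 to the contribution of $H_1$ to $m_1$, and the dispersive estimate to the other terms. For large $C_1$ this gives
$$
m_1\le a+\tfrac12m_1+Cm_2^{r-1},\qquad m_2\le a+Cb\,m_1+Cm_2^{r-1}.
$$
Thus $m_2\le Cb(a+m_2^{r-1})$. If $n_1$ is large, the condition $\varrho\le1$ makes $b(ba)^{r-2}$ small. A continuity argument then gives $m_2\le Cba$ and $m_1\le Ca$ for all $t<\tau$. Consequently,
$$
\|H(s)\|_{Y'}\le Cba(1+s)^{\sigma-\beta},\qquad s<\tau. \tag{4.6}
$$

On $\{\tau=\infty\}$, estimates (2.1) and (4.6) give $\|w(t)\|_X\le Cba$. Estimate (4.5) also gives
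$$
\|e^{it'\Delta}w(t)\|_Y\le Cba(1+t+t')^{\sigma-\beta},\qquad t'\ge0.
$$
These two bounds imply $\|w(t)\|_X\le\varrho(1+t)^{-(\beta-\alpha-\sigma)_+}$.

The process $u+w$ solves (1.1) from $\phi'$, with $dW$ replaced by $dW+h\,dt$, where
$$
h(s)=\mathbf 1_{s<\tau}\,Q^{-1}\big(i\Pi_{R(s)}H(s)\big).
$$
By (4.6) and Lemma B.2, $\|h(s)\|_U\le CaA^{n_1}(1+s)^{n_1\delta-\beta}$ for a suitable $n_1(d,m)$. If $n_1\delta<\alpha-\frac12$, then $\int_0^\infty\|h\|_U^2\,ds\le\varrho^2$ almost surely.

By Girsanov's theorem and Pinsker's inequality, the law of the path $u+w$ is within total variation distance $\varrho$ of the law of $u(\cdot\,;\phi')$. On an enlarged probability space there is therefore a process $u'$ with the latter law such that $\mathbb P(u'\ne u+w)\le\varrho$. The pair $(u,u')$ is the required coupling. ∎

## Appendix A. Strichartz estimates

Let $G(\rho)=\int_0^\rho g$ and $p(\rho)=\rho g(\rho)-G(\rho)$. By Assumption 2.1, both are nonnegative and at most $C\min(\rho,\rho^2)$. Throughout this appendix, $I$ is a compact interval and $v\in C(I;\Sigma^1)$ solves
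$$
\partial_tv=i\Delta v-iF(v)+h,\qquad h\in L^1(I;\Sigma^1). \tag{A.1}
$$
Put $\rho=|v|^2$, $j=2\operatorname{Im}(\bar v\nabla v)$ and $\mathsf S=4\operatorname{Re}(\nabla\bar v\otimes\nabla v)+2p(\rho)I_d$. In the sense of distributions,
$$
\partial_t\rho+\operatorname{div}j=2\operatorname{Re}(\bar vh),\qquad \partial_tj+\operatorname{Div}\mathsf S=\nabla\Delta\rho+2\operatorname{Im}(\bar h\nabla v+\bar v\nabla h). \tag{A.2}
$$
At this regularity, these identities and those below follow by regularizing the linear equation with source $-iF(v)+h\in L^1(I;\Sigma^1)$.

We first record forced versions of the Morawetz estimate [15] and the pseudoconformal law [10].

**Lemma A.1.** *We have*
$$
\int_I\!\int\langle x\rangle^{-3}(|v|^2+|\nabla v|^2)\le C\sup_I\|v\|_2\|\nabla v\|_2+C\int_I\!\int|h|(|v|+|\nabla v|). \tag{A.3}
$$
*Moreover, for $t_0\le t$ in $I$ and $J(s)=x+2i(s-t_0)\nabla$,*
$$
\int_{t_0}^t\langle Jv,-iJF(v)\rangle\,ds\le\int_{t_0}^t\Big[C(s-t_0)K(v)+4(s-t_0)^2\langle F(v),h\rangle\Big]ds. \tag{A.4}
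$$

*Proof.* For (A.3), test the second identity in (A.2) against $\nabla\langle x\rangle$, and integrate by parts to remove the derivative from $h$. Then use $p\ge0$, $\nabla^2\langle x\rangle\ge\langle x\rangle^{-3}I_d$ and $-\Delta^2\langle x\rangle\ge(d-1)(d-3)\langle x\rangle^{-3}$.

For (A.4), put $\tau=s-t_0$. We have $J^2=|x|^2+2i\tau(2x\cdot\nabla+d)-4\tau^2\Delta$ and $\frac d{ds}\int G(\rho)=2\langle F(v),i\Delta v+h\rangle$. Therefore
$$
\langle Jv,-iJF(v)\rangle=-2d\tau\int p(\rho)-2\tau^2\frac d{ds}\int G(\rho)+4\tau^2\langle F(v),h\rangle .
$$
Integrate by parts in time and discard the nonpositive terms. ∎

**Theorem A.2** (Serre [20, Theorem 2.3]). *Let $\mathsf A$ be a bounded, compactly supported field of symmetric positive semidefinite matrices of size $d+1$ on $\mathbb R^{1+d}$. If its row-wise divergence is a finite measure, then*
$$
\int(\det\mathsf A)^{1/d}\le C_d\,\|\operatorname{Div}\mathsf A\|_{\mathcal M}^{1+1/d}.
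$$

Suppose that the divergence of the time row has mass at most $a_1$, and that of the other rows has mass at most $a_2$. Change time to $t'=\kappa t$, and multiply the time row and the time column by $\kappa$. The theorem gives
$$
\kappa^{1+2/d}\int(\det\mathsf A)^{1/d}\le C(\kappa^2a_1+\kappa a_2)^{1+1/d}.
$$
With $\kappa=a_2/a_1$, this becomes
$$
\int(\det\mathsf A)^{1/d}\le Ca_1^{1/d}a_2. \tag{A.5}
$$

We now prove the nonlinear estimate for the Strichartz-admissible pair $(q,r)$. The notation $\omega$, $D$, $\|\cdot\|_T$ is that of Section 3.

**Proposition A.3.** *Let $T\ge1$ and $|I|\le8T$. If $v$ solves (A.1) and*
$$
\sup_I\|v\|_T^2+\int_I\!\int Dv\,Dh\le\Lambda,
$$
*then*
$$
\int_I\|\omega^{2/3}v\|_r^q\,dt\le CT^{1/3}\Lambda^{q/2}.
$$

*Proof.* Fix a dyadic number $\kappa\ge1$. Let $\Omega=\{\kappa\le\omega<2\kappa\}$ and $\ell=\frac16(T/\kappa)^{1/3}\le\kappa T/6$. Choose a cutoff $0\le\chi\le1$ that equals one on $\{\kappa/2\le\omega\le3\kappa\}$, is supported in $\{\kappa/4\le\omega\le4\kappa\}$, and satisfies $|\nabla^n\chi|\le C_n(\kappa T)^{-n}$. Choose a real $\eta\in C_c^\infty(B_2)$ equal to one on $B_1$, and put $\eta_\ell=\ell^{-d/2}\eta(\cdot/\ell)$. Define
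$$
\mathsf A=\mathbf 1_I(t)\left[\eta_\ell^2*\left(\chi\begin{pmatrix}\rho&j^{\mathsf T}\\ j&\mathsf S\end{pmatrix}\right)+\begin{pmatrix}0&0\\0&\big(|\nabla\eta_\ell|^2*(\chi\rho)\big)I_d\end{pmatrix}\right],
$$
where the convolutions are in $x$. This field is bounded and compactly supported. It is positive semidefinite because, for $(s,\nu)\in\mathbb R\times\mathbb R^d$,
$$
s^2\rho+2s\,\nu\cdot j+\nu\cdot\mathsf S\nu=|sv-2i\nu\cdot\nabla v|^2+2p(\rho)|\nu|^2\ge4(\nu\cdot\nabla|v|)^2. \tag{A.6}
$$

*Upper bound.* On the support of $\chi$, at each time,
$$
\int\rho\le C\Lambda\kappa^{-2},\qquad \int|j|\le C\Lambda\kappa^{-1},\qquad \int|\mathsf S|\le C\Lambda .
$$
Compute $\operatorname{Div}\mathsf A$ from (A.2). The endpoints of $I$, the terms containing $\nabla\chi$, and the terms containing $h$ have mass at most $C\Lambda\kappa^{-2}$ in the time row. In the other rows they have mass at most $C\Lambda\kappa^{-1}$.

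The remaining terms are $\eta_\ell^2*(\chi\nabla\Delta\rho)$ and $\nabla\big(|\nabla\eta_\ell|^2*(\chi\rho)\big)$, both in the spatial rows. Move all derivatives off $\rho$. Their mass is then at most $CT\ell^{-3}\Lambda\kappa^{-2}\le C\Lambda\kappa^{-1}$. By (A.5),
$$
\int_I\!\int(\det\mathsf A)^{1/d}\le C\Lambda^{1+1/d}\kappa^{-1-2/d}. \tag{A.7}
$$

*Lower bound.* Fix $t\in I$ and a point $x$ within distance $\ell$ of $\Omega$. Let $\varphi=\eta_\ell(x-\cdot)|v(t)|$ and $\mathsf M=\int\nabla\varphi\otimes\nabla\varphi$. We have $\chi=1$ on $B(x,2\ell)$, so $\mathsf A_{00}(t,x)=\|\varphi\|_2^2$. By (A.6), the quadratic form of $\mathsf A(t,x)$ at $(s,\nu)$ is at least $\frac12\nu\cdot\mathsf M\nu$ for every $s$. Taking the Schur complement gives
$$
\det\mathsf A\ge2^{-d}\|\varphi\|_2^2\det\mathsf M .
$$
Apply Sobolev's inequality after a linear change of variables of determinant one, and optimize over that change. This gives $\|\varphi\|_{2d/(d-2)}^2\le C(\det\mathsf M)^{1/d}$. By Hölder's inequality,
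$$
C(\det\mathsf A)^{1/d}\ge\|\varphi\|_2^{2/d}\|\varphi\|_{2d/(d-2)}^2\ge\|\varphi\|_r^q\ge\ell^{-d-1}n(x)^{q/r},\qquad n(x):=\int_{\Omega\cap B(x,\ell)}|v|^r .
$$
Since $q<r$ and $n\le\|v\|_{L^r(\Omega)}^r$,
$$
\int n^{q/r}\,dx\ge\|v\|_{L^r(\Omega)}^{q-r}\int n\,dx=|B_1|\,\ell^d\,\|v\|_{L^r(\Omega)}^q .
$$
Combining this with (A.7), we obtain
$$
\int_I\|v\|_{L^r(\Omega)}^q\,dt\le CT^{1/3}\Lambda^{q/2}\kappa^{-4/3-2/d}.
$$
Multiply by $\kappa^{2q/3}=\kappa^{4/3+4/(3d)}$ and sum over $\kappa$, using $q<r$ again. ∎

## Appendix B. Auxiliary results

**Lemma B.1.** *Let $\theta=\langle x\rangle^{-2/(d+1)}$.*

1. *We have $K(u)\le C(\|u\|_Y^r+\|u\|_Y^4)$ and $\|F(u)\|_{Y'}+\|F(u)\|_2\le C\big(K(u)^{1/2}+K(u)\big)$. The map $F:Y\to Y'$ is Lipschitz on bounded sets.*
2. *If $\|w\|_Y\le1$, then $\|F(w)\|_{Y'}\le C\|w\|_Y^{r-1}$. Moreover, $F(u+w)-F(u)=H_1+H_2$ with*
$$
\|\theta^{-1}H_1\|_{Y'}\le C(1+\Phi(u))\|\theta w\|_Y,\qquad \|H_2\|_{Y'}\le C\|w\|_Y^{r-1}.
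$$

*Proof.* The first two bounds follow from $2<r<4$ and from $|F(u)|^s\le C\min(|u|^2,|u|^4)$ for $\frac43\le s\le2$.

Let $V(u)=\min(1,|u|^2)$. Splitting according to whether $|w|\le|u|$, we write $F(u+w)-F(u)=H_1+H_2$ with $|H_1|\le CV(u)|w|$ and $|H_2|\le CV(w)|w|$. For any function $V$, Hölder's inequality gives
$$
\|Vw\|_{Y'}\le C\big(\|V\|_2+\|V\|_{(d+1)/2}\big)\|w\|_Y .
$$
For $s\in\{2,\frac{d+1}2\}$ we have $\|V(u)\|_s^s\le K(u)$ and $\|\theta^{-2}V(u)\|_s^s\le\Phi(u)$. The remaining claims follow, since $2r/(d+1)=r-2$. ∎

*Proof of Proposition 2.4.* By (2.1) and Lemma B.1, the contraction principle gives local existence, uniqueness and continuous dependence. Since
$$
\|F(u)\|_2\le\|F(\zeta)\|_2+C\|u-\zeta\|_2,
$$
Gronwall's lemma bounds $\|u-\zeta\|_2$ on bounded time intervals. This bounds $K(u)$, then $\|F(u)\|_{Y'}$, and then $\|u\|_X$. So the solution is global. ∎

Let $\eta_R=R^d\eta(R\,\cdot)$, where $\eta$ is now a smooth probability density supported in $B_1$. Put $\Pi_RH=\eta_R*(\mathbf 1_{B_R}H)$ and $\tilde k(t)=(1+t^{-1/(2d)})k(t)$. The function $\tilde k$ is integrable.

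**Lemma B.2.** *There is $c=c(d)>0$ such that, for $R\ge1$ and $t>0$,*
$$
\|\theta S(t)(1-\Pi_R)H\|_Y\le CR^{-c}\tilde k(t)\|\theta^{-1}H\|_{Y'},\qquad \|\Pi_RH\|_{\Sigma^m}\le CR^{2m+d}\|H\|_{Y'} .
$$

*Proof.* The second bound follows from Young's inequality and the support of $\Pi_RH$.

For the first, let $n=R^{1/(5d)}$. Because of the weights, the part of $H$ outside $B_n$ and the part of the output outside $B_n$ contribute at most $Cn^{-2/(d+1)}k(t)$ to the operator norm.

The remaining operator acts from $B_n$ to $B_n$ by convolution with $E_t-E_t*\eta_R$, where
$$
E_t(x)=e^{-\lambda t}(4\pi it)^{-d/2}e^{i|x|^2/4t}.
$$
On $B_{2n}$ this kernel is at most $Ct^{-d/2-1}n/R$. The operator norm is therefore at most
$$
Cn^{2d+1}R^{-1}t^{-d/2-1}\le CR^{-1/2}t^{-d/2-1}.
$$
It is also at most $Ck(t)$. Take the geometric mean of these two bounds, with weight $1/(2d^2)$ on the first. ∎

**Lemma B.3.** *For all $n,\eta>0$, we have $\mathbb E\xi^n+\sup_t\mathbb E\xi_t^n<\infty$ and $\inf_t\mathbb P(\xi_t\le\eta)>0$.*

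*Proof.* Extend $W$ to negative times and let $\bar Z(t)=\int_{-\infty}^te^{-(t-s)}Q\,dW(s)$. This process is stationary, and $\sup_{[0,1]}\|\bar Z\|_*$ has all moments. Hence $\bar Z$ is a centered Gaussian element of the separable Banach space of continuous $\Sigma^{3d}$-valued paths that are $o(|s|^{\delta/2})$ at infinity. Its norm
$$
\bar\xi=\sup_{s\in\mathbb R}\,(1+|s|)^{-\delta/2}\|\bar Z(s)\|_*
$$
has all moments, and $\mathbb P(\bar\xi\le\eta)>0$ for every $\eta>0$. Since $Z(t)=\bar Z(t)-e^{-t}\bar Z(0)$, stationarity shows that $\xi$ and each $\xi_t$ are stochastically dominated by $2\bar\xi$. ∎

## References

[1] S. Armstrong and C. Smart, Quantitative stochastic homogenization of convex integral functionals, *Ann. Sci. Éc. Norm. Supér.* 49 (2016).

[2] Z. Brzeźniak, B. Ferrario and M. Zanella, Ergodic results for the stochastic nonlinear Schrödinger equation with large damping, *J. Evol. Equ.* 23 (2023).

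[3] Y. Chen, S. Xiang, Z. Zhang and J.-C. Zhao, Exponential mixing for the randomly forced NLS equation, arXiv:2506.10318.

[4] J. Colliander, M. Grillakis and N. Tzirakis, Improved interaction Morawetz inequalities for the cubic nonlinear Schrödinger equation on $\mathbb R^2$, *Int. Math. Res. Not.* (2007).

[5] J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schrödinger equation in $\mathbb R^3$, *Ann. of Math.* 167 (2008).

[6] A. Debussche and C. Odasso, Ergodicity for a weakly damped stochastic non-linear Schrödinger equation, *J. Evol. Equ.* 5 (2005).

[7] W. E, J. Mattingly and Ya. Sinai, Gibbsian dynamics and ergodicity for the stochastically forced Navier–Stokes equation, *Comm. Math. Phys.* 224 (2001).

[8] J.-P. Eckmann, C.-A. Pillet and L. Rey-Bellet, Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures, *Comm. Math. Phys.* 201 (1999).

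[9] I. Ekren, I. Kukavica and M. Ziane, Existence of invariant measures for the stochastic damped Schrödinger equation, *Stoch. Partial Differ. Equ. Anal. Comput.* 5 (2017).

[10] J. Ginibre and G. Velo, On a class of nonlinear Schrödinger equations. II. Scattering theory, general case, *J. Funct. Anal.* 32 (1979).

[11] M. Hairer and J. Mattingly, Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing, *Ann. of Math.* 164 (2006).

[12] V. Jakšić and C.-A. Pillet, Ergodic properties of classical dissipative systems I, *Acta Math.* 181 (1998).

[13] J. U. Kim, Invariant measures for a stochastic nonlinear Schrödinger equation, *Indiana Univ. Math. J.* 55 (2006).

[14] S. Kuksin and A. Shirikyan, *Mathematics of Two-Dimensional Turbulence*, Cambridge University Press, 2012.

[15] J.-E. Lin and W. Strauss, Decay and scattering of solutions of a nonlinear Schrödinger equation, *J. Funct. Anal.* 30 (1978).

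[16] R. Liu, K. Lu and L. Shi, Polynomial mixing for the 3D damped cubic nonlinear Schrödinger equation with degenerate noise, arXiv:2609.08645.

[17] F. Merle, P. Raphaël, I. Rodnianski and J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schrödinger equations, *Invent. Math.* 227 (2022).

[18] V. Nersesyan and T. Pan, Polynomial mixing for the weakly damped stochastic nonlinear Schrödinger equation on the whole space, arXiv:2609.08935.

[19] H. D. Nguyen and K. Seong, Polynomial mixing for the stochastic Schrödinger equation with large damping in the whole space, arXiv:2512.24599.

[20] D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 35 (2018); arXiv:1705.00331.

[21] T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schrödinger equations, *Dyn. Partial Differ. Equ.* 4 (2007).

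[22] T. Tao, A global compact attractor for high-dimensional defocusing non-linear Schrödinger equations with potential, *Dyn. Partial Differ. Equ.* 5 (2008).
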